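# Classification of actions of amenable locally compact groups on injective factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two strictly outer actions of a second countable amenable locally compact group on the hyperfinite II₁ factor are cocycle conjugate. This extends Ocneanu's theorem to all such groups and proves a conjecture of Houdayer and Marrakchi. More generally, we classify actions of these groups on injective factors of types II and III by the module and the characteristic invariant, under a relative commutant condition that is automatic for discrete groups.

## 1. Introduction

Groups are locally compact and second countable, von Neumann algebras have separable predual, and actions and 1-cocycles are continuous. We write $R$ for the hyperfinite II₁ factor. Actions $\alpha,\beta$ of $G$ are *cocycle conjugate* if $\operatorname{Ad}c_g\circ\alpha_g=\sigma\beta_g\sigma^{-1}$ for an isomorphism $\sigma$ and an $\alpha$-cocycle $c$. They are *strongly* cocycle conjugate if $\sigma$ can be taken approximately inner. An action on $N$ is *strictly outer* if $N'\cap(N\rtimes G)=Z(N)$.

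### Known results

For discrete amenable groups, actions on injective factors were classified by Connes, Jones, Ocneanu, Sutherland, Takesaki, Kawahigashi and Katayama [Co75, Jo, Oc, ST, KwST, KtST]. Masuda [Ma] gave a proof that is independent of the type.

Uniqueness of the strictly outer action on $R$ is known for three further classes:

- compact groups, by Masuda and Tomatsu [MT07];
- amenable groups with a compact open subgroup, by Nishihara [Ni];
- $G=\mathbb R$, by Houdayer and Marrakchi [HM], who used the classification of Rokhlin flows [MT16].

For abelian groups, uniqueness is also known assuming the Rokhlin property [Sh] or a trivial bicentralizer [HM]. Here the *bicentralizer* $B(R,\alpha)$ consists of the elements of $R$ that asymptotically commute with every bounded net $(x_i)$ such that $\|\alpha_g(x_i)-x_i\|_2\to0$ locally uniformly.

### New results

Our first theorem is Conjecture H of [HM], in the separable setting. To our knowledge it is new already for $\mathbb R^2$, the Heisenberg group and the $ax+b$ group.

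**Theorem A.** *Let $G$ be amenable. Any two strictly outer actions of $G$ on $R$ are cocycle conjugate. For an action $\alpha$ of $G$ on $R$, the following are equivalent:*

1. *$\alpha$ has the Rokhlin property in the sense of* [HM];
2. *$\alpha$ is faithful and $B(R,\alpha)=\mathbb C$;*
3. *$\alpha$ is strictly outer.*

The equivalence (1)⇔(2) is [HM, Theorem F]. Strictly outer actions on $R$ exist for every $G$ [Va].

We also treat actions that are not outer. For an action $\alpha$ on an algebra $N$ with centre $Z$, let $H=\{g:\alpha_g\text{ is inner}\}$ be its *inner part*. Call $\alpha$ **regular** if $H$ is closed and
$$N'\cap(N\rtimes G)\subset N\rtimes H .$$
Strictly outer actions are the regular actions with $H=\{e\}$. The *characteristic extension* of a regular action is the Polish group
$$E_\alpha=\{(u,h)\in U(N)\times H:\operatorname{Ad}u=\alpha_h\},\qquad 1\to U(Z)\to E_\alpha\to H\to1,$$
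with the $G$-action $g\cdot(u,h)=(\alpha_g(u),ghg^{-1})$. It records $H$, the action on $Z$ and the characteristic invariant.

**Theorem B.** *Let $G$ be amenable. Let $N$ be an injective von Neumann algebra of type II₁ or II$_\infty$, with centre $Z$ and faithful normal semifinite trace $\tau$. Two regular actions $\alpha,\beta$ of $G$ on $N$ are strongly cocycle conjugate if and only if the following hold:*

- *$\tau\circ\alpha_g=\tau\circ\beta_g$ for all $g$;*
- *they have the same inner part $H$;*
- *there is an equivariant isomorphism of topological groups $E_\alpha\to E_\beta$ inducing the identity on $U(Z)$ and on $H$.*

Let $M$ be a type III factor with core $\tilde M$ and trace-scaling flow $\theta$. An action $\alpha$ of $G$ on $M$ extends canonically to an action $\tilde\alpha_{(g,t)}=\tilde\alpha_g\theta_t$ of $G\times\mathbb R$ on $\tilde M$. Since $\theta$ scales the trace, the inner part of $\tilde\alpha$ is a subgroup $H$ of $G$.

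**Theorem C.** *Let $\alpha,\beta$ be actions of an amenable group $G$ on injective type III factors $M_1,M_2$, with $\tilde\alpha$ and $\tilde\beta$ regular. Then $\alpha$ and $\beta$ are cocycle conjugate if and only if they have the same $H$ and there is a $(G\times\mathbb R)$-equivariant topological isomorphism $E_{\tilde\alpha}\to E_{\tilde\beta}$ that induces the identity on $H$ and is given on central unitaries by an isomorphism $Z(\tilde M_1)\to Z(\tilde M_2)$. If $M_1=M_2$ and the latter isomorphism is the identity, the cocycle conjugacy can be taken strong.*

For discrete $G$, regularity is automatic on factors and on their cores (Lemma 6.1). So Theorems B and C contain the classification of genuine actions in [KtST, Ma]. For trivial $G$, Theorem C is the Connes–Krieger–Haagerup classification by the flow of weights. We do not use that classification, except through [KwST] in the last sentence of Theorem C.

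**Corollary D.**

1. *Every strictly outer Borel cocycle action of an amenable group on $R$ can be perturbed to a genuine action.*
2. *A flow $\alpha$ on an injective type III factor $M$ has the Rokhlin property if $\tilde M'\cap(\tilde M\rtimes_\alpha\mathbb R)=Z(\tilde M)$.*

Statement (2) was conjectured in [MT16, §8], and its converse is proved there. We do not classify non-regular actions, such as the flows with dense inner part treated in [HM].

### Method

The main difficulty is to produce central sequences on which $G$ acts both nontrivially and continuously. We obtain them in §3 as the entries of the square root of a Gram matrix
$$\Big[\,|U|^{-1}\!\int_G\overline{\xi_i(s)}\,\xi_j(s)\,\alpha_s(u^*v)\,ds\,\Big]_{(i,u),(j,v)} .$$
Here $U$ is a large finite group of almost central unitaries, $\xi_1$ is an almost invariant vector, and $\xi_2=f\xi_1$ with $|f|=1$. Amenability controls how $G$ moves these entries. Regularity and a reverse martingale argument show that the off-diagonal block stays large.

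In §4, a central limit theorem and correlated sampling turn these sequences into Rokhlin towers. No tilings or structure theory of $G$ are needed. In §5 we conclude by the Evans–Kishimoto intertwining argument [EK], as in [Ma, MT16]. A reader interested only in Theorem A may take $N=R$ and $H=\{e\}$ throughout.

## 2. Preliminaries

In §§2–5, $N,Z,\tau$ are as in Theorem B and $G$ is amenable. We fix a left Haar measure $|\cdot|$ and an equivalent probability measure $\nu$ on $G$. The left and right regular representations are $\lambda$ and $\rho$.

By Connes' theorem [Co76; Ta, Ch. XVI], $N\cong Z\bar\otimes B(\mathcal H)\bar\otimes R$ with $\dim\mathcal H\in\{1,\infty\}$. Write $R=\bigotimes M_2$ and put
$$B_n=B(\mathcal H)\otimes M_2^{\otimes n},\qquad N_n=B_n'\cap N .$$
*An automorphism of $N$ is approximately inner if and only if it fixes $Z$ pointwise and preserves $\tau$.* Indeed, these conditions are closed. Conversely, such an automorphism sends a minimal projection of $B_n$ to an equivalent projection. It therefore agrees with an inner automorphism on $Z\bar\otimes B_n$, and $\bigcup_nL^2(Z\bar\otimes B_n)$ is dense in $L^2(N)$.

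Automorphisms act on $L^2(N)=L^2(N,\tau)$ by their standard unitary implementations, and $\operatorname{Aut}N$ carries the resulting strong topology. Fix a dense sequence $(\eta_i)_{i\ge1}$ in the unit sphere of $L^2(N)$. For an operator $T$ on $L^2(N)$ put
$$\|T\|_\circ^2=\sum_i2^{-i}\|T\eta_i\|^2 .$$
We apply this both to elements of $N$ and to differences of automorphisms.

Left and right multiplication by a self-adjoint $x$ have a joint spectral measure. Hence
$$\|[f(x),\eta]\|\le\operatorname{Lip}(f)\,\|[x,\eta]\|.\tag{2.1}$$
Rectangular matrices over $N$ are regarded as corners of square ones. Their $L^p$-norms refer to $\tau\otimes\operatorname{Tr}$, with $\operatorname{Tr}$ *not* normalized. For such a matrix $x$ we write $x\eta=x(\eta\otimes1)$ and $\eta x=(\eta\otimes1)x$. For $A,B\in L^2$, the Powers–Størmer inequality gives
$$\big\||A|-|B|\big\|^2\le\|A^*A-B^*B\|_1\le\|A-B\|(\|A\|+\|B\|).\tag{2.2}$$

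**Lemma 2.1.** *Let $\eta\in L^2(N)_+$ and $x_n\in N\bar\otimes B(\mathbb C^{d_n},\mathcal K)$, with $\|x_n\eta\|$ bounded and $\|x_n\eta-\eta x_n\|\to0$. Then $\|[|x_n|,\eta]\|\to0$ and $\big\||x_n|\eta-|x_n\eta|\big\|\to0$.*

*Proof.* Write $x=x_n$. For a finite rank projection $q$ on $\mathcal K$, apply (2.1) to the absolute value of $\begin{pmatrix}0&(qx)^*\\qx&0\end{pmatrix}$ and let $q\uparrow1$. This gives the Araki–Yamagami type inequality (cf. [AY])
$$\|[|x|,\eta]\|\le\sqrt2\,\|x\eta-\eta x\|.$$
Since $|s-\sqrt{st}|\le|s-t|$, the positive vector $|x|^{1/2}\eta|x|^{1/2}$ is within $\|[|x|,\eta]\|$ of $|x|\eta$. The vectors $|x|\eta$ and $x\eta$ have the same absolute value, so (2.2) finishes the proof. ∎

**Lemma 2.2.** *Let $\gamma$ be an action. If actions $\gamma^j$ satisfy $\int\|\gamma^j_g-\gamma_g\|_\circ^2\,d\nu\to0$, then $\gamma^j\to\gamma$ locally uniformly. If $\gamma$-cocycles $c^j$ satisfy $\int\|c^j_g-1\|_\circ^2\,d\nu\to0$, then $c^j\to1$ locally uniformly.*

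*Proof.* Consider the unitary representations $U^j_g=\gamma^j_g$, respectively $U^j_g=c^j_g\gamma_g$, and $U_g=\gamma_g$. Passing to subsequences, we may assume $U^j_g\to U_g$ strongly for almost every $g$. Then $U^j(f)\to U(f)$ strongly, uniformly for $f$ in compact subsets of $L^1(G)$. Since $U^j_gU^j(f)=U^j(\lambda_gf)$, we get $U^j_g\zeta\to U_g\zeta$ locally uniformly for $\zeta=U(f)\eta$, and hence for all $\zeta$. ∎

A *random element* is an element of $L^\infty(\Sigma)\bar\otimes N$, where $\Sigma$ is an auxiliary probability space on which $G$ acts trivially. Integration over $\Sigma$ is denoted by $\mathbb E$. A bounded sequence $(x_n)$ of random elements is *central* if $\mathbb E\|[x_n,\eta]\|^2\to0$ for all $\eta\in L^2(N)$. It is *null* if it tends to $0$ $*$-strongly.

Central sequences form a $*$-algebra that is invariant under $\operatorname{Aut}N$. They asymptotically commute with every fixed random vector, so they commute with every fixed random element modulo null sequences. The product of a null sequence with a central or constant sequence is null.

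## 3. Central sequences with prescribed covariance

In §§3–4, $\alpha$ is a regular action on $N$ with inner part $H$. Put $\mathcal M=N\bar\otimes B(L^2G)$ and define $\pi:N\to N\bar\otimes L^\infty(G)$ by $\pi(x)(s)=\alpha_s(x)$. By the Digernes–Takesaki theorem [Ta, §X.1], the fixed point algebra of $\bar\alpha=\alpha\otimes\operatorname{Ad}\lambda$ is
$$\mathcal M^{\bar\alpha}=\pi(N)\vee\rho(G)=N\rtimes G .$$

**Lemma 3.1.** *The algebra $\mathcal Z=\pi(N)'\cap\mathcal M$ commutes with $L^\infty(G/H)$.*

*Proof.* The algebra $\mathcal Z$ is $\bar\alpha$-invariant and contains $L^\infty(G)$. By regularity, $\mathcal Z^{\bar\alpha}\subset\pi(N)\vee\rho(H)$, which commutes with $L^\infty(G/H)$. So it suffices to show that $\mathcal Z$ equals $\mathcal Z_0=\mathcal Z^{\bar\alpha}\vee L^\infty(G)$. This is Landstad duality [La], and we recall the argument.

Let $f,k,k'\in C_c(G)$ and $x\in f\mathcal Z$. Since $\int\bar\alpha_g(|k|^2)\,dg$ is a finite scalar, and likewise for $f$, the integral $\int\bar\alpha_g(xk)\,dg$ converges weakly to an element of $\mathcal Z^{\bar\alpha}$. Hence
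$$\int\bar\alpha_g(x)K(g,\cdot)\,dg\in\mathcal Z_0\qquad\text{for }K(g,s)=k(g^{-1}s)k'(s).$$
These $K$ span a dense subspace of $C_c(G\times G)$ in the inductive limit topology. So the same holds for $K(g,s)=h(g)k'(s)$ with $h\in C_c(G)$. Letting $h\to\delta_e$ and then $k',f\to1$ gives $\mathcal Z\subset\mathcal Z_0$. ∎

The next lemma is where injectivity enters. Averaging over an injective subalgebra is also the starting point of [Ha87].

**Lemma 3.2.** *There are finite subgroups $U_n\subset U(N)$ with the following properties.*

*(a) $\max_{u\in U_n}\|[u,\eta]\|\to0$ for every $\eta\in L^2(N)$.*

*(b) For every $S\in L^1(\mathcal M)$ and every unitary $f\in L^\infty(G/H)$, the averages $S_n=|U_n|^{-1}\sum_{u\in U_n}\pi(u)S\pi(u)^*$ satisfy $\|fS_nf^*-S_n\|_1\to0$.*

*Proof.* Any choice $U_n\subset U(N_n)$ satisfies (a), because $N_n$ commutes with $L^2(Z\bar\otimes B_n)$. Since $B_n$ is a type I factor, Lemma 3.1 gives
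$$\pi(N_n)'\cap\mathcal M=\pi(B_n)\vee\mathcal Z\subset\mathcal C:=L^\infty(G/H)'\cap\mathcal M .$$
The algebra $N_n$ is generated by an increasing sequence $(U_{n,k})_k$ of finite groups of unitaries: use Pauli matrices and symmetries in $Z$.

Suppose $\psi\in\mathcal M_*$ vanishes on $\mathcal C$. The norm of its average over $\pi(U_{n,k})$ is the norm of its restriction to $\pi(U_{n,k})'\cap\mathcal M$. These algebras decrease to a subalgebra of $\mathcal C$. By weak$^*$ compactness of the unit ball, the norms tend to $0$ as $k\to\infty$.

Such $\psi$ form a separable space. So we can choose $U_n=U_{n,k(n)}$ for which the averages of every such $\psi$ tend to $0$. Now take $\psi=fSf^*-S$ and note that $f$ commutes with $\pi(N)$. ∎

**Proposition 3.3.** *Let $\xi\in L^2(G)$ be a unit vector and let $f:G/H\to\mathbb T$ be Borel. There are finite square matrices $b_n=b_n(\xi,f)$ over $N$, depending measurably on $f$, such that the following hold for all unit vectors $\eta\in L^2(N)_+$ and all $g\in G$.*

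*(i) The entries $b_{uv}$ of $b_n$ satisfy $\sum_{u,v}b_{uv}^*b_{uv}\le2$ and $\sum_{u,v}b_{uv}b_{uv}^*\le2$.*

*(ii) $\|[b_n,\eta]\|\to0$.*

*(iii) $\displaystyle\limsup_n\Big|\langle\alpha_g(b_n)\eta,b_n\eta\rangle-\int f(g^{-1}s)\overline{f(s)}\,|\xi(s)|^2ds\Big|\le3\|\lambda_g\xi-\xi\|^{1/2}.$*

*Proof.* Let $a_n(\xi)\in N\bar\otimes B(\ell^2U_n,L^2G)$ be the operator whose $u$-th column is $|U_n|^{-1/2}\pi(u)(1\otimes\xi)$. Form the row $x_n=(a_n(\xi),a_n(f\xi))$. Then $x_n^*x_n$ is the $2\times2$ block matrix displayed in §1, with $\xi_1=\xi$ and $\xi_2=f\xi$. Define $b_n$ from the off-diagonal block of its square root:
$$b_n(\xi,f)=\sqrt2\,|x_n|_{12}.$$
With $f_g(s)=f(g^{-1}s)$, the formula for $x_n^*x_n$ gives
$$\alpha_g(b_n(\xi,f))=b_n(\lambda_g\xi,f_g).\tag{3.1}$$

We have $b_nb_n^*\le2(x_n^*x_n)_{11}$ and $b_n^*b_n\le2(x_n^*x_n)_{22}$. All diagonal entries of $x_n^*x_n$ equal $|U_n|^{-1}$. This proves (i).

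By Lemma 3.2(a) and dominated convergence,
$$\|x_n\eta-\eta x_n\|^2=\frac2{|U_n|}\sum_u\int|\xi(s)|^2\,\|[u,\alpha_s^{-1}\eta]\|^2\,ds\to0 .$$
Also $\|x_n\eta\|^2=2$. So Lemma 2.1 gives (ii), together with
$$\|b_n(\xi,f)\eta-\mathbf b_n(\xi,f)\|\to0,\qquad\text{where }\mathbf b_n(\xi,f)=\sqrt2\,|x_n\eta|_{12}.\tag{3.2}$$
The map $\xi\mapsto a_n(\xi)\eta$ is a linear isometry. Hence (2.2) gives, for unit vectors $\xi,\xi'$,
$$\|\mathbf b_n(\xi,f)-\mathbf b_n(\xi',f)\|^2\le8\|\xi-\xi'\|.\tag{3.3}$$

We now compute $\mathbf b_n$ asymptotically. Drop the index $n$, and write $\approx$ when the difference tends to $0$ in $L^2$. Put $A=a_n(\xi)\eta$, so that $x_n\eta=(A,fA)$. Take left polar decompositions
$$A=Dv,\qquad(A,fA)=D'(w_1,w_2),$$
where $D=(AA^*)^{1/2}$ and $D'=(D^2+fD^2f^*)^{1/2}$.

The operator $D^2$ is the average of $\eta^2\otimes e_\xi$ over $\pi(U_n)$, where $e_\xi$ is the projection onto $\mathbb C\xi$. Lemma 3.2(b) and (2.2) therefore give $fD\approx Df$ and $D'\approx\sqrt2D$. Since $D'w_1=A$,
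$$\mathbf b_n(\xi,f)=\sqrt2\,w_1^*fDv\approx\sqrt2\,w_1^*Dfv\approx w_1^*D'fv=A^*fv=v^*Dfv .$$
The partial isometry $v$ does not depend on $f$, and $vv^*D=D$. Moreover $Dfv\approx fA$. So for two such functions $f,f'$,
$$\lim_n\langle\mathbf b_n(\xi,f'),\mathbf b_n(\xi,f)\rangle=\lim_n\langle f'A,fA\rangle=\langle f'\xi,f\xi\rangle.\tag{3.4}$$
In particular $\|\mathbf b_n(\xi,f)\|\to1$. Now (iii) follows from (3.1)–(3.4) with $f'=f_g$. ∎

Next we replace these matrices by single elements. The use of random coefficients with a fourth moment bound comes from [Ha85].

**Proposition 3.4.** *There exist a continuous positive definite function $C:G\to(0,1]$ with $C^{-1}(1)=H$, and functions $\delta_m:G\to[0,\infty)$ tending to $0$ pointwise, with the following property. For each $m$ there is a central sequence $(x_n)$ of self-adjoint random elements with $\|x_n\|\le m^{1/12}$, $\mathbb Ex_n=0$ and*
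$$\limsup_n\big|\psi\big(\mathbb E(x_n\alpha_g(x_n))\big)-C(g)\psi(1)\big|\le\delta_m(g)\|\psi\|\qquad(g\in G,\ \psi\in N_*).$$

*Proof.* Choose a real unit vector $\zeta\in L^2(G/H)\otimes\ell^2$ whose stabilizer under left translation is exactly $H$. For instance, take a weighted direct sum of a dense sequence of real unit vectors. Let $(\Xi_s)_{s\in G/H}$ be a jointly measurable centred Gaussian process with covariance $\langle s\zeta,t\zeta\rangle$, and put $f(s)=\exp(i\,\Xi_{s^{-1}})$. For every $s$,
$$\mathbb E\,f(g^{-1}s)\overline{f(s)}=\exp(-\tfrac12\|g\zeta-\zeta\|^2)=:C(g).$$
By amenability, choose unit vectors $\xi_m\in L^2(G)$ with $\|\lambda_g\xi_m-\xi_m\|\to0$ for every $g$.

Fix $m$ and put $b_n=b_n(\xi_m,f)$. Let $(y_i)$ list the real and imaginary parts of the entries of $b_n$. Then $\sum y_i^2\le2$ by (i). Put $z_n=\sum_i\epsilon_iy_i$, where the $\epsilon_i$ are independent random signs, independent of $f$. Averaging over the signs gives $\mathbb E_\epsilon z_n^2\le2$ and
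$$\mathbb E_\epsilon z_n^4=\Big(\sum_iy_i^2\Big)^2+\sum_{i,j}y_iy_j^2y_i+\sum_{i,j}y_iy_jy_iy_j-2\sum_iy_i^4\le12 .$$
Here the third sum is the product of a row and a column, each of norm at most $2$.

For a unit vector $\eta\ge0$ we have $\mathbb E_\epsilon\|[z_n,\eta]\|^2=\|[b_n,\eta]\|^2\to0$. Also, by (ii),
$$\begin{aligned}\mathbb E_\epsilon\langle z_n\alpha_g(z_n)\eta,\eta\rangle&=\tfrac12\langle\alpha_g(b_n)\eta,b_n\eta\rangle+\tfrac12\overline{\langle\eta\,\alpha_g(b_n),\eta\, b_n\rangle}\\&=\operatorname{Re}\langle\alpha_g(b_n)\eta,b_n\eta\rangle+o(1).\end{aligned}$$
All these quantities are uniformly bounded, so we may integrate over $f$ using Fatou's lemma. By (iii), and by decomposing $\psi$ into four positive functionals, $z_n$ satisfies the required covariance estimate with constant $6\|\lambda_g\xi_m-\xi_m\|^{1/2}$.

Finally let $x_n=\max(-T,\min(z_n,T))$ with $T=m^{1/12}$. This sequence is central by (2.1), and it has mean zero by symmetry. Since $\mathbb E(z_n-x_n)^2\le12/T^2$, Cauchy–Schwarz shows that truncation changes the covariance by at most $10/T$ in norm. ∎

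## 4. Rokhlin towers

Let $(X^j_s)_{s\in G}$, $j\ge1$, be independent centred Gaussian processes with covariance $C(s^{-1}t)$. We write $\mathbf P$ and $\mathbf E$ for probability and expectation on the space they generate. The substitution $X^j_s\mapsto X^j_{gs}$ defines a probability-preserving automorphism $F\mapsto F^g$ of the algebra of random variables.

For a finitely supported $h:\mathbb N\times G\to\mathbb R$, put $X(h)=\sum h(j,s)X^j_s$. A *trigonometric polynomial* is a finite sum $F=\operatorname{Re}\sum_ha_he^{iX(h)}$. These are dense in real $L^2(\mathbf P)$.

**Lemma 4.1.** *For every trigonometric polynomial $F$ there is a central sequence $(y_n)$ of self-adjoint random elements such that, for almost every $g$ and all integers $p,q\ge0$,*
$$\mathbb E\big(y_n^p\,\alpha_g(y_n^q)\big)\to\mathbf E\big(F^p(F^g)^q\big)\,1\quad\text{weakly}.$$

*Proof.* Suppose $F$ involves only $X^1,\dots,X^J$. Fix $m$. For $j\le J$ and $k\le m$, take independent copies $(x^{jk}_n)_n$ of the sequence in Proposition 3.4. For a multi-index $\mathbf n=(n_{jk})$ put
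$$W(h)=\prod_{j,k}\exp\Big(\frac i{\sqrt m}\sum_sh(j,s)\,\alpha_s(x^{jk}_{n_{jk}})\Big),\qquad y_{m,\mathbf n}=\operatorname{Re}\sum_ha_hW(h),$$
with the product taken in a fixed order. The $y_{m,\mathbf n}$ are uniformly bounded. With $(gh)(j,s)=h(j,g^{-1}s)$, we have $\alpha_g(W(h))=W(gh)$ and $X(h)^g=X(gh)$.

Let $\operatorname{Lim}$ denote the iterated upper limit in which the $n_{jk}$ tend to infinity one after another. By (2.1), each factor of $W(h)$ is a central sequence in its own index. Thus $\operatorname{Lim}\mathbb E\|[y_{m,\mathbf n},\eta]\|^2=0$ for every $\eta$.

Consider a word $\mathcal W=W(h_1)^{\varepsilon_1}\cdots W(h_d)^{\varepsilon_d}$ with $\varepsilon_l=\pm1$, and put $h=\sum\varepsilon_lh_l$. We claim that
$$\lim_m\operatorname{Lim}\big|\psi(\mathbb E\mathcal W)-\psi(1)\,\mathbf Ee^{iX(h)}\big|=0\qquad(\psi\in N_*).\tag{4.1}$$

Let $P^{jk}$ be the product, in order, of the $d$ factors of $\mathcal W$ with index $(j,k)$. Write them as $\exp(iz_l/\sqrt m)$, where $\|z_l\|=O(m^{1/12})$. In norm,
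$$P^{jk}=1+\frac i{\sqrt m}\sum_lz_l-\frac1m\Big(\frac12\sum_lz_l^2+\sum_{l<l'}z_lz_{l'}\Big)+O(m^{-5/4}).$$
Let $\sigma_j^2$ be the variance of $\sum_sh(j,s)X^j_s$. Since $C$ is symmetric, Proposition 3.4 gives
$$\limsup_{n_{jk}}\Big|\psi'(\mathbb EP^{jk})-\Big(1-\frac{\sigma_j^2}{2m}\Big)\psi'(1)\Big|\le o(1/m)\,\|\psi'\|,\tag{4.2}$$
where $o(1/m)$ does not depend on $\psi'\in N_*$.

Suppose $n_{jk}$ is the innermost index. By centrality, $\mathcal W-\mathcal W'P^{jk}$ is null as $n_{jk}\to\infty$, where $\mathcal W'$ is $\mathcal W$ with the $(j,k)$ factors deleted. By independence, $\mathbb E(\mathcal W'P^{jk})=\mathbb E\mathcal W'\,\mathbb EP^{jk}$. Apply (4.2) with $\psi'=\psi(\mathbb E\mathcal W'\,\cdot\,)$, and repeat with $\mathcal W'$. After $Jm$ steps,
$$\operatorname{Lim}\Big|\psi(\mathbb E\mathcal W)-\psi(1)\prod_j\Big(1-\frac{\sigma_j^2}{2m}\Big)^m\Big|\le Jm\cdot o(1/m)\,\|\psi\| .$$
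This proves (4.1).

Expanding into words, for every $g,p,q,\psi$ we obtain
$$\lim_m\operatorname{Lim}\big|\psi\big(\mathbb E(y_{m,\mathbf n}^p\alpha_g(y_{m,\mathbf n}^q))\big)-\psi(1)\,\mathbf E(F^p(F^g)^q)\big|=0 .$$
By Fatou's lemma, the same holds for the $\nu$-integral of this bounded error. Enumerate the triples $(p,q,\psi)$, with $\psi$ in a countable dense subset of $N_*$. Choose $y_n$ among the $y_{m,\mathbf n}$ so that the first $n$ integrated errors, and $\mathbb E\|[y_n,\eta_i]\|^2$ for $i\le n$, are below $2^{-n}$. This sequence has the required properties. ∎

The next lemma is purely probabilistic. It selects a point of a Følner set almost equivariantly. Its last step is correlated sampling, as in [KT].

**Lemma 4.2.** *Let $L\subset G$ be compact with $|L|>0$, and let $\varepsilon>2\int|gL\triangle L|/|L|\,d\nu(g)$. For every neighbourhood $V$ of $e$ there is a random variable $\kappa$, taking finitely many values in $L$, such that*
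$$\int\mathbf P\big(g\kappa^g\notin\kappa VH\big)\,d\nu(g)<\varepsilon .$$

*Proof.* Choose $\delta>0$ so that the hypothesis still holds with $\varepsilon-2\delta$ in place of $\varepsilon$. Choose an open neighbourhood $V_0$ of $e$ with $V_0^{-1}V_0\subset V$. By compactness, there is $C_0<1$ with $C\le C_0$ on $L^{-1}L\setminus V_0H$. Choose a finite ordered set $S\subset L$ such that for every $s\in L$ some $t\in S$ has $C(s^{-1}t)>(1+C_0)/2$.

First consider a single process $X$. Let $\kappa_0$ be the first point of $S$ at which $X|_S$ is maximal. Put $Y_s=\exp(aX_s-a^2/2)$, so $\mathbf EY_s=1$. Under the probability $Y_s\,d\mathbf P$, the vector $(X_t)_{t\in S}$ has the law of $(X_t+aC(s^{-1}t))_{t\in S}$. Therefore, for $a$ large and all $s\in L$,
$$\mathbf E\big(Y_s;\ \kappa_0\notin sV_0H\big)\le\mathbf P\big(\max_S|X_t|\ge a(1-C_0)/4\big)\le\delta .$$
By stationarity, $\mathbf E(Y_s;\ g\kappa_0^g\notin sV_0H)\le\delta$ for all $s\in gL$.

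Let $\mathsf D_g$ be the event $g\kappa_0^g\notin\kappa_0VH$. On this event, $\kappa_0$ and $g\kappa_0^g$ cannot both lie in one set $sV_0H$. Put $T=\int_LY_s\,ds$, so that $T^g=\int_{gL}Y_s\,ds$. Then
$$\mathbf ET=|L|,\qquad\mathbf E|T-T^g|\le|gL\triangle L|,\qquad\mathbf E(T;\mathsf D_g)\le|gL\triangle L|+2\delta|L| .$$
For $t>0$ define
$$\mathsf B_{g,t}=\big(\{T>t\}\triangle\{T^g>t\}\big)\cup\big(\{T>t\}\cap\mathsf D_g\big).$$
Integrating in $t$ gives
$$\int_0^\infty\!\!\int\mathbf P(\mathsf B_{g,t})\,d\nu(g)\,dt<\varepsilon|L|=\varepsilon\int_0^\infty\mathbf P(T>t)\,dt .$$
So we can fix $t$ with $\int\mathbf P(\mathsf B_{g,t})\,d\nu(g)<\varepsilon\,\mathbf P(T>t)$.

Now let $\kappa$ be the value of $\kappa_0$ for the first copy $X^j$ that satisfies $T>t$. Given $g$, consider the first copy that satisfies $T>t$ or $T^g>t$. If this copy lies outside $\mathsf B_{g,t}$, then it determines both $\kappa$ and $\kappa^g$, and $g\kappa^g\in\kappa VH$. By independence, it lies in $\mathsf B_{g,t}$ with probability
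$$\frac{\mathbf P(\mathsf B_{g,t})}{\mathbf P(T>t\text{ or }T^g>t)}\le\frac{\mathbf P(\mathsf B_{g,t})}{\mathbf P(T>t)} .$$
Integrating in $g$ finishes the proof. ∎

**Theorem 4.3 (towers).** *For every $\varepsilon>0$ there is a compact $L\subset G$ such that, for every neighbourhood $V$ of $e$, the following exist:*

- *points $s_1,\dots,s_r\in L$;*
- *central sequences of random projections $(e_{k,n})_n$, $1\le k\le r$, with $\sum_ke_{k,n}=1$;*
- *measurable functions $p_{kl}\ge0$ on $G$, with $p_k=\sum_lp_{kl}(g)$ independent of $g$ and $\sum_kp_k=1$.*

*They satisfy, for almost every $g$,*
$$\mathbb E\|e_{k,n}\,\zeta\,\alpha_g(e_{l,n})\|^2\to p_{kl}(g)\|\zeta\|^2\qquad\text{for all }\zeta\in L^2(N),\tag{4.3}$$
*and*
$$\int\sum_{(k,l):\ gs_l\notin s_kVH}p_{kl}(g)\,d\nu(g)<\varepsilon.\tag{4.4}$$

*Proof.* The Følner condition provides $L$ as in Lemma 4.2. Let $s_1,\dots,s_r$ be the values of $\kappa$. Approximate $\sum_kk\,1_{\{\kappa=s_k\}}$ in $L^2(\mathbf P)$ by a trigonometric polynomial $F$. Partition $\mathbb R$ into intervals $I_k\supset[k-\frac13,k+\frac13]$ whose endpoints are not atoms of the law of $F$. Put
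$$p_{kl}(g)=\mathbf P(F\in I_k,\ F^g\in I_l).$$
If the approximation is close enough, (4.4) holds.

Take $y_n$ from Lemma 4.1 and put $e_{k,n}=1_{I_k}(y_n)$. By the case $q=0$ of that lemma, the spectral measure of $y_n$ for the functional $\mathbb E\langle\,\cdot\,\zeta,\zeta\rangle$ converges weakly to $\|\zeta\|^2$ times the law of $F$. So for each real polynomial $P$ and each $\zeta$,
$$\mathbb E\|(e_{k,n}-P(y_n))\zeta\|^2\to\mathbf E|1_{I_k}(F)-P(F)|^2\,\|\zeta\|^2,$$
and the same holds for right multiplication. The constant on the right can be made arbitrarily small by the choice of $P$.

It follows that $(e_{k,n})_n$ is central. By Lemma 4.1 it also follows that $\mathbb E(e_{k,n}\alpha_g(e_{l,n}))\to p_{kl}(g)1$ weakly for almost every $g$. This gives (4.3), because by centrality its left side equals $\mathbb E\langle e_{k,n}\alpha_g(e_{l,n})\zeta,\zeta\rangle+o(1)$. ∎

**Lemma 4.4 (gluing).** *Given such a tower and $v_1,\dots,v_r\in U(N)$, there are random unitaries $w_n$ with the following property. Let $\Phi(w,w')\in L^2(N)$ be a finite sum of products. Suppose each product consists of one fixed vector, fixed elements of $N$, and letters $w,w^*,w',w'^*$, with all unprimed letters to the left of all primed letters. Then, whenever $g$ satisfies (4.3),*
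$$\mathbb E\|\Phi(w_n,\alpha_g(w_n))\|^2\to\sum_{k,l}p_{kl}(g)\,\|\Phi(v_k,\alpha_g(v_l))\|^2 .$$

*Proof.* Write $v_k=e^{ih_k}$ with $h_k$ self-adjoint, and put $w_n=\exp(i\sum_ke_{k,n}h_ke_{k,n})$. By centrality, $w_n-\sum_kv_ke_{k,n}$ is null. Substitute this expression in $\Phi$. Move every $e_{k,n}$ to the far left and every $\alpha_g(e_{l,n})$ to the far right. Up to an error tending to zero, the result is
$$\sum_{k,l}e_{k,n}\,\Phi(v_k,\alpha_g(v_l))\,\alpha_g(e_{l,n}).$$
The summands are orthogonal, and (4.3) applies. ∎

By dominated convergence, these limits can be integrated in $g$ and summed over the vectors $\eta_i$.

## 5. Proof of Theorem B

If $\operatorname{Ad}c_g\circ\alpha_g=\sigma\beta_g\sigma^{-1}$ with $\sigma$ approximately inner, then $\sigma$ fixes $Z$ and all traces. The map $(u,h)\mapsto(\sigma^{-1}(c_hu),h)$ is then the required isomorphism. We prove the converse.

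### Marked actions

Identify $E_\alpha$ and $E_\beta$ with one extension $E$, with quotient map $p:E\to H$. This map is open, since the groups are Polish. A *marked action* is a pair $(\gamma,\iota)$ where $\gamma$ is a regular action with inner part $H$, and $\iota:E\to U(N)$ is a continuous homomorphism such that
$$\iota|_{U(Z)}=\mathrm{id},\qquad\operatorname{Ad}\iota(x)=\gamma_{p(x)},\qquad\gamma_g(\iota(x))=\iota(g\cdot x).$$
For two marked actions $(\gamma,\iota)$ and $(\gamma',\iota')$, the unitary $\iota'(x)\iota(x)^*$ depends only on $p(x)$. It defines a continuous $\gamma|_H$-cocycle, which we denote by $\iota'\iota^*$.

Fix a reference marking $\iota_0$. The map $(\gamma,\iota)\mapsto(\gamma,\iota\iota_0^*)$ embeds the set $\mathcal X$ of marked actions in
$$C(G,\operatorname{Aut}N)\times C(H,U(N)).$$
We give this product the topology of locally uniform convergence, metrized by a sum of metrics on the two factors.

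The *perturbation* of $(\gamma,\iota)$ by a $\gamma$-cocycle $c$ is the marked action $(\operatorname{Ad}c\circ\gamma,\ x\mapsto c_{p(x)}\iota(x))$. For $c_g=w\gamma_g(w^*)$ this is the *unitary conjugate* $(\operatorname{Ad}w\circ\gamma\circ\operatorname{Ad}w^*,\ w\iota w^*)$.

**Lemma 5.1 (stability).** *Suppose the perturbations of $(\gamma,\iota)$ by cocycles $c^j$ converge to $(\gamma,\iota)$. Then there are unitaries $w_j$ such that $\operatorname{Ad}w_j\to\mathrm{id}$ and $w_j^*c^j_g\gamma_g(w_j)\to1$ locally uniformly.*

*Proof.* By Lemma 2.2, it suffices to show that $\inf_w\Delta(w,c^j)\to0$, where
$$\Delta(w,c)=\|\operatorname{Ad}w-\mathrm{id}\|_\circ^2+\int\|w^*c_g\gamma_g(w)-1\|_\circ^2\,d\nu(g).$$
Given $\varepsilon>0$, take $L$ from Theorem 4.3 for $\gamma$, and a compact $K$ with $\nu(K)>1-\varepsilon$.

By hypothesis, $\operatorname{Ad}c^j_s\to\mathrm{id}$ locally uniformly on $G$, and $c^j_h\to1$ locally uniformly on $H$. Also $c_s^*c_g\gamma_g(c_t)=\gamma_s(c_{s^{-1}gt})$ for any cocycle $c$. So for large $j$, the cocycle $c=c^j$ satisfies
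$$\|\operatorname{Ad}c_s-\mathrm{id}\|_\circ^2<\varepsilon\qquad(s\in L),$$
$$\|c_s^*c_g\gamma_g(c_t)-1\|_\circ^2<\varepsilon\qquad(s,t\in L,\ g\in K,\ s^{-1}gt\in H).$$

Fix such a $j$. The triples in $L\times L\times K$ at which the last inequality fails form a compact set. Its image under $(s,t,g)\mapsto s^{-1}gt$ misses $H$, so it misses $VH$ for some neighbourhood $V$ of $e$.

Take a tower for this $V$ and glue the unitaries $v_k=c_{s_k}$. By Lemma 4.4 and (4.4),
$$\lim_n\mathbb E\,\Delta(w_n,c)\le\varepsilon+\varepsilon+4\varepsilon+4\varepsilon .$$
The last two terms account for $g\notin K$ and for the pairs in (4.4). Hence $\inf_w\Delta(w,c)\le10\varepsilon$. ∎

**Lemma 5.2 (approximation).** *Let $(\alpha,\iota)$ and $(\beta,\iota')$ be marked actions with every $\beta_g\alpha_g^{-1}$ approximately inner. Suppose there are unitaries $u_j$ with $u_j\iota(x)u_j^*\to\iota'(x)$ strongly for all $x\in E$. Then $(\beta,\iota')$ is a limit of unitary conjugates of $(\alpha,\iota)$.*

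*Proof.* Let $\nu_H$ be a probability measure on $H$ equivalent to its Haar measure. For a unitary $w$, put $k_{p(x)}(w)=w\iota(x)w^*\iota'(x)^*$. This is a $\beta|_H$-cocycle. By Lemma 2.2, it suffices to show that the infimum over $w$ of
$$\Delta(w)=\int\|\operatorname{Ad}w\circ\alpha_g\circ\operatorname{Ad}w^*-\beta_g\|_\circ^2\,d\nu+\int\|k_h(w)-1\|_\circ^2\,d\nu_H$$
is zero.

Given $\varepsilon>0$, take $L$ from Theorem 4.3 for $\alpha$. Take compact sets $K\subset G$ and $K'\subset H$ of measure greater than $1-\varepsilon$. For a unitary $u$, put $\Theta_s=\beta_s\circ\operatorname{Ad}u\circ\alpha_s^{-1}$. This automorphism is approximately inner, and
$$\Theta_s\alpha_g\Theta_t^{-1}=\beta_s\circ(\operatorname{Ad}u\circ\alpha_{s^{-1}gt}\circ\operatorname{Ad}u^*)\circ\beta_t^{-1},$$
$$\Theta_s(\iota(x))\,\iota'(x)^*=\beta_s\big(k_{s^{-1}p(x)s}(u)\big).$$
For $h\in H$ we have $\operatorname{Ad}u\circ\alpha_h\circ\operatorname{Ad}u^*=\operatorname{Ad}k_h(u)\circ\beta_h$. By Lemma 2.2, $k_h(u_j)\to1$ locally uniformly. So for $u=u_j$ with $j$ large,
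$$\|\Theta_s\alpha_g\Theta_t^{-1}-\beta_g\|_\circ^2<\varepsilon\qquad(s,t\in L,\ g\in K,\ s^{-1}gt\in H),$$
$$\|\Theta_s(\iota(x))\iota'(x)^*-1\|_\circ^2<\varepsilon\qquad(s\in L,\ p(x)\in K').$$
As before, the first inequality persists for $s^{-1}gt\in VH$ when $V$ is small.

Take a tower for this $V$ and glue arbitrary unitaries $v_k$. Lemma 4.4 applies to the first integrand in $\Delta$, because
$$\|(\operatorname{Ad}w\circ\alpha_g\circ\operatorname{Ad}w^*-\beta_g)\eta\|=\|w\alpha_g(w^*)\,\alpha_g(\eta)-\beta_g(\eta)\,w\alpha_g(w^*)\| .$$
It yields
$$\begin{aligned}\inf_w\Delta(w)\le{}&\int\sum_{k,l}p_{kl}(g)\|\operatorname{Ad}v_k\circ\alpha_g\circ\operatorname{Ad}v_l^*-\beta_g\|_\circ^2\,d\nu\\&+\sum_lp_l\int\|k_h(v_l)-1\|_\circ^2\,d\nu_H .\end{aligned}$$
Let $\operatorname{Ad}v_k\to\Theta_{s_k}$ for each $k$. By dominated convergence and (4.4), the right side tends to a number at most $9\varepsilon+5\varepsilon$. ∎

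**Lemma 5.3 (intertwining).** *If each of two marked actions is a limit of unitary conjugates of the other, then the underlying actions are strongly cocycle conjugate.*

*Proof.* Call the marked actions $\mathbf x_0,\mathbf x_1$, with underlying actions $\gamma^0,\gamma^1$. Unitary conjugation acts by homeomorphisms of $\mathcal X$, so their two orbits have the same closure. Fix a complete metric on the Polish space $\mathcal P=\overline{\operatorname{Int}}N\times C(G,U(N))$.

We construct marked actions $\mathbf x_n=(\gamma^n,\iota_n)$, with $\mathbf x_{n+2}$ unitarily conjugate to $\mathbf x_n$, and pairs $(\sigma_n,u^n)\in\mathcal P$ such that
$$\gamma^n_g=\operatorname{Ad}u^n_g\circ\sigma_n\gamma_g^{\,n\bmod2}\sigma_n^{-1},\tag{5.1}$$
where $u^n$ is a cocycle for $\sigma_n\gamma^{\,n\bmod2}\sigma_n^{-1}$. For $n=0,1$ take the pair $(\mathrm{id},1)$.

Suppose $\mathbf x_n$ and its pair are given. For a $\gamma^n$-cocycle $c$ and any unitary $w$, put $c'_g=w^*c_g\gamma^n_g(w)$. Then $\operatorname{Ad}c\circ\gamma^n$ has a presentation of the form (5.1), with the pair
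$$\big(\operatorname{Ad}w\circ\sigma_n,\ \ g\mapsto w\,c'_gu^n_g\,w^*\big).\tag{5.2}$$
By Lemma 5.1, $\mathbf x_n$ has an open neighbourhood $O_n$ with the following property. Whenever the perturbation of $\mathbf x_n$ by $c$ lies in $O_n$, we can choose $w$ so that (5.2) is within $2^{-n}$ of $(\sigma_n,u^n)$. We take $O_n$ of diameter less than $2^{-n}$, and $O_n\subset O_{n-1}$ if $n\ge2$.

For $n\ge1$, having chosen $O_n$, pick a unitary conjugate $\mathbf x_{n+1}$ of $\mathbf x_{n-1}$ inside $O_n$. For $n=1$, give it any pair satisfying (5.1). For $n\ge2$ it lies in $O_{n-1}$, so we can give it a pair within $2^{-(n-1)}$ of $(\sigma_{n-1},u^{n-1})$.

The even pairs and the odd pairs both converge in $\mathcal P$, and the cocycle identities pass to the limit. By (5.1), $\gamma^{2n}$ and $\gamma^{2n+1}$ converge to actions that are strongly cocycle conjugate to $\gamma^0$ and $\gamma^1$ respectively. The two limits coincide because $\mathbf x_n,\mathbf x_{n+1}\in O_n$. ∎

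### End of the proof

The hypotheses of Theorem B give marked actions $(\alpha,\iota)$ and $(\beta,\iota')$. Each $\beta_g\alpha_g^{-1}$ fixes $Z$ and $\tau$, so it is approximately inner. If $H$ is trivial, then $\iota=\iota'$, and Lemmas 5.2 and 5.3 finish the proof.

In general, we first match the markings by inducing the $\alpha|_H$-cocycle $k=\iota'\iota^*$ to $G$. Let $Q=G/H$ and let $q\mapsto\tilde q$ be a Borel section. Put
$$m(g,q)=\tilde q^{-1}\,g\,\widetilde{g^{-1}q}\in H .$$
On $\bar N=N\bar\otimes B(L^2Q)$ define
$$c_g=d_g\,(1\otimes\lambda^Q_g),\qquad d_g\in N\bar\otimes L^\infty(Q),\quad d_g(q)=\alpha_{\tilde q}(k_{m(g,q)}).$$
The identity $m(gg',q)=m(g,q)\,m(g',g^{-1}q)$ shows that $c$ is an $(\alpha\otimes\mathrm{id})$-cocycle. It is Borel, hence continuous.

Let $\bar\iota$ be the marking of the perturbation of $(\alpha\otimes\mathrm{id},\iota\otimes1)$ by $c$. It takes values in $N\bar\otimes L^\infty(Q)$, and
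$$\bar\iota(x)(q)=\alpha_{\tilde q}\big(k_{\tilde q^{-1}p(x)\tilde q}\big)\,\iota(x)=\alpha_{\tilde q}\beta_{\tilde q}^{-1}(\iota'(x)).$$
Choose countably valued Borel maps $u_j:Q\to U(N)$ with $\operatorname{Ad}u_j(q)\to\alpha_{\tilde q}\beta_{\tilde q}^{-1}$ for every $q$. Then
$$u_j(\iota'(x)\otimes1)u_j^*\to\bar\iota(x),\qquad u_j^*\,\bar\iota(x)\,u_j\to\iota'(x)\otimes1 .$$

Amplification preserves regularity, so Lemmas 5.2 and 5.3 apply on $\bar N$. They give a cocycle $v$ and an approximately inner automorphism $\sigma$ of $\bar N$ with
$$\operatorname{Ad}v_g\circ(\alpha_g\otimes\mathrm{id})=\sigma(\beta_g\otimes\mathrm{id})\sigma^{-1}.\tag{5.3}$$

It remains to remove the amplification. Let $e$ be a minimal projection of $B(L^2Q)$. Then $\sigma(1\otimes e)\sim1\otimes e$. Indeed, if $N$ is finite, these projections have the same centre-valued dimension. Otherwise both are properly infinite with central support $1$.

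So there is a unitary $w$ with $\operatorname{Ad}w\circ\sigma=\sigma_0\otimes\mathrm{id}$. Replace $\sigma$ by this automorphism and $v_g$ by $wv_g(\alpha_g\otimes\mathrm{id})(w^*)$. Then (5.3) forces $v_g$ to commute with $1\otimes B(L^2Q)$, so $v_g\in N$. Finally, $\sigma_0$ fixes $Z$ and $\tau$, so it is approximately inner. ∎

## 6. Proofs of the remaining results

### Proof of Theorem A

A strictly outer action on $R$ is regular, with $H=\{e\}$ and $E=\mathbb T$. So uniqueness follows from Theorem B. In view of [HM, Theorem F], it remains to prove (2)⇔(3).

**(3)⇒(2).** Faithfulness is clear. Let $a\in R$ with $\delta=\|a-\tau(a)\|_2^2>0$. Given $\varepsilon>0$, take $L$ from Theorem 4.3.

Let $U$ be a finite group of unitaries generating $M_2^{\otimes n}$. As $n\to\infty$, the average over $u\in U$ of $\|[\alpha_s(u),a]\|_2^2$ tends to $2\delta$, uniformly for $s\in L$. Fix $U$ such that this average is at least $\delta$ on $L$. Choose $V$ with $\|\alpha_t(u)-u\|_2^2<\varepsilon$ for all $t\in V$ and $u\in U$, and take a tower for $V$.

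Some $u\in U$ has $\sum_kp_k\|[\alpha_{s_k}(u),a]\|_2^2\ge\delta$. Gluing $v_k=\alpha_{s_k}(u)$ gives
$$\lim_n\mathbb E\|[w_n,a]\|_2^2\ge\delta,\qquad\lim_n\mathbb E\int\|\alpha_g(w_n)-w_n\|_2^2\,d\nu\le5\varepsilon .$$
Since $\|[w_n,a]\|_2^2\le4\delta$, the event $\|[w_n,a]\|_2^2\ge\delta/2$ has probability at least $1/8$ for large $n$. By Markov's inequality, there is then a unitary $w\in R$ with
$$\|[w,a]\|_2^2\ge\delta/2,\qquad\int\|\alpha_g(w)-w\|_2^2\,d\nu\le50\varepsilon .$$
Let $\varepsilon\to0$ and apply Lemma 2.2 to the cocycles $w^*\alpha_g(w)$. This shows $a\notin B(R,\alpha)$.

**(2)⇒(3).** Let $x\in\pi(R)'\cap\mathcal M$. For a bounded almost invariant net $(x_i)$, we have $\pi(x_i)-x_i\otimes1\to0$ $*$-strongly. Hence all slices $(\mathrm{id}\otimes\omega)(x)$ lie in $B(R,\alpha)=\mathbb C$, and $x\in1\otimes B(L^2G)$.

Thus $x$ commutes with the functions $s\mapsto\psi(\alpha_s(y))$, for $y\in R$ and $\psi\in R_*$. By faithfulness these generate $L^\infty(G)$, so $x\in L^\infty(G)$. If also $x\in R\rtimes G$, then $x$ is translation invariant and hence scalar. ∎

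### Proof of Theorem C

Necessity follows from functoriality of the core. For sufficiency, identify the two centres with $Z$ by the given isomorphism, and fix a faithful normal state $\mu$ on $Z$.

Each core is injective of type II$_\infty$ and contains a projection $e$ with $\tau(ze)=\mu(z)$ for all $z\in Z$. So each is isomorphic over $Z$, with its trace, to
$$\big(Z\bar\otimes R\bar\otimes B(\ell^2),\ \mu\otimes\tau_R\otimes\operatorname{Tr}\big).$$
We may therefore regard $\tilde\alpha$ and $\tilde\beta$ as actions on one algebra $N$, scaling $\tau$ in the same way. Theorem B gives a $(G\times\mathbb R)$-cocycle $c$ and an automorphism $\sigma$ fixing $Z$ and $\tau$, with
$$\operatorname{Ad}c\circ\tilde\alpha=\sigma\tilde\beta\sigma^{-1}.$$

Every cocycle of a trace-scaling flow is a coboundary [CT; Ta, §XII.1]. After composing $\sigma$ with an inner automorphism and changing $c$ accordingly, we may assume $c_{(e,t)}=1$. Then $\sigma$ intertwines the two flows, so it maps $M_2$ onto $M_1$. The cocycle identity gives
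$$c_{(g,0)}=c_{(g,t)}=\theta_t(c_{(g,0)}),$$
so $c_{(g,0)}\in M_1$. Restricting to $M_1$ gives the cocycle conjugacy.

Suppose $M_1=M_2$ and the isomorphism of centres is the identity. Then no identification of cores is needed. The automorphism $\sigma$ preserves $\tau$ and commutes with $\theta$, so it is the canonical extension of $\sigma|_{M_1}$. That restriction therefore has trivial module, and it is approximately inner by [KwST, Theorem 1]. ∎

### Regularity on the core

**Lemma 6.1.** *Let $\alpha$ be an action of $G$ on a type III factor $M$, and put $N=\tilde M$.*

*(a) If $G$ is discrete, then $\tilde\alpha$ is regular.*

*(b) If $G=\mathbb R^d$, then $N'\cap(N\rtimes(G\times\mathbb R))=N'\cap(N\rtimes G)$.*

For a discrete group acting on a factor, regularity is immediate from Fourier coefficients.

*Proof.* (a) Let $P=N\rtimes_\theta\mathbb R$, with implementing unitaries $\lambda_t$. By the relative commutant theorem [CT], $N'\cap P=Z$. The $g$-th Fourier coefficient of an element of $N'\cap(P\rtimes G)$ lies in
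$$I_g=\{x\in P:yx=x\tilde\alpha_g(y)\text{ for all }y\in N\}.$$

Suppose $I_g\ne0$. The polar part of an element of $I_g$ lies in $I_g$. Its left and right supports lie in $Z$ and correspond under $\tilde\alpha_g$. The space $I_g$ is invariant under $\operatorname{Ad}\lambda_t$, and $\theta$ is ergodic on $Z$. A maximality argument therefore gives a unitary $v\in I_g$, and then $I_g=Zv$.

The dual action satisfies $\hat\theta_p(v)=z_pv$ with $z_p\in U(Z)$. It fixes $Z$ and commutes with $\operatorname{Ad}\lambda_t$, so $z_p$ is $\theta$-invariant. Thus $p\mapsto z_p$ is a scalar character, and $v\in U(N)\lambda_t$ for some $t$. Since $\operatorname{Ad}v^*|_N=\tilde\alpha_g$ preserves $\tau$, we get $t=0$. Hence $g\in H$ and $I_g\subset N$, which proves regularity.

(b) We use a distribution argument in the spirit of [CT, HM]. Put $\Gamma=\mathbb R^{d+1}$ and write $\alpha$ for $\tilde\alpha$. Then $\tau\circ\alpha_s=e^{-\ell(s)}\tau$, where $\ell$ is the last coordinate. Extend $\alpha_s$ to measurable operators, so that $\|\alpha_s(y)\|_1=e^{-\ell(s)}\|y\|_1$. Let $\mathcal S\subset L^1(N)$ be the Fréchet space of smooth vectors. Convolution shows that $\mathcal S\cap N$ is dense in $\mathcal S$.

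Let $x\in\pi(N)'\cap(N\bar\otimes B(L^2\Gamma))$. A kernel $Y\in C_c^\infty(\Gamma^2,L^1(N))$ defines an integrable operator, as one sees by expanding it in a Fourier series. Moreover $\Lambda(Y)=(\tau\otimes\operatorname{Tr})(xY)$ is continuous in $Y$.

Take $k\in C_c^\infty(\Gamma^2)$ and $y\in\mathcal S\cap N$. Both $\pi(y)\cdot xk=x\pi(y)k$ and $xk\cdot\pi(y)$ are integrable. If $ab$ and $ba$ are both integrable, they have the same trace [BK]. Hence
$$\Lambda\big((s,t)\mapsto(\alpha_s-\alpha_t)Y(s,t)\big)=0$$
for $Y=k\otimes y$. By density, this holds for all $Y\in C_c^\infty(\Gamma^2,\mathcal S)$.

Suppose $\ell(s)>\ell(t)$ on the support of $k$, and put
$$Y(s,t)=-k(s,t)\sum_{n\ge0}\alpha_{n(s-t)-t}(y).$$
The series converges in $C_c^\infty(\Gamma^2,\mathcal S)$, because each derivative of the $n$-th term is bounded by a polynomial in $n$ times $e^{-cn}$, with $c>0$. Also $(\alpha_s-\alpha_t)Y=k\otimes y$. So $\Lambda(k\otimes y)=0$. The case $\ell(s)<\ell(t)$ is symmetric.

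It follows that $x$ commutes with every projection $1_{\{\ell>a\}}$, and hence with the unitaries $e^{ip\ell}$. These implement the dual action of the last factor $\mathbb R$, whose fixed point algebra in $N\rtimes\Gamma$ is $N\rtimes G$. ∎

### Proof of Corollary D

(1) Let $(\alpha,u)$ be the cocycle action, and let $\beta$ be a strictly outer genuine action on $R$ [Va]. Every 2-cocycle on a properly infinite algebra is a coboundary [Su, Theorem 4.1.3]. So $(\alpha\otimes\mathrm{id},u\otimes1)$ can be perturbed to an action on $R\bar\otimes B(\ell^2)$, which is strictly outer and preserves the trace.

Theorem B now gives (5.3) with a Borel family $v$ satisfying
$$v_g\,(\alpha_g\otimes\mathrm{id})(v_h)\,(u_{g,h}\otimes1)\,v_{gh}^*=1 .$$
The argument after (5.3) lets us take $v_g\in R$.

(2) By Lemma 6.1(b), the action $\tilde\alpha$ of $\mathbb R^2$ is strictly outer. Let $\beta$ be a Rokhlin flow on $R$ [MT16]. The core of $M\bar\otimes R$ is $\tilde M\bar\otimes R$.

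An element of the relative commutant of $\tilde M\bar\otimes R$ in its crossed product by $\mathbb R^2$ lies in $\mathcal Z\bar\otimes R$, where $\mathcal Z$ is the algebra of Lemma 3.1 for $\tilde\alpha$. It therefore commutes with $L^\infty(\mathbb R^2)$, so it belongs to $\tilde M\bar\otimes R$. Thus the extension of $\alpha\otimes\beta$ to the core is also strictly outer, and it has the same action on the centre as $\tilde\alpha$.

By Theorem C, $\alpha$ is cocycle conjugate to the Rokhlin flow $\alpha\otimes\beta$. The Rokhlin property is invariant under cocycle conjugacy. ∎
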